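# The Lichtenbaum–Quillen property for Lubin–Tate spectra and the chromatic tower

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ausoni and Rognes conjectured that the algebraic K-theory of a suitably finite $K(n)$-local ring spectrum is $v_{n+1}$-periodic in high degrees. We prove this for the Lubin–Tate spectra $E_n$ at all heights and primes, and for the $K(2)$-local sphere at $p\ge5$. We prove the corresponding statement for $\mathrm{tmf}$, for the $K(n)$-local category when $p-1\nmid n$, and for the $E(n)$-local sphere when $p>n+1$. The main new tool is that, over a commutative ring spectrum that is itself periodic in high degrees, the Segal conjecture for THH alone implies the Lichtenbaum–Quillen property for TC.

## 1. Introduction

Fix a prime $p$. Write $S$ for the sphere, $F(m)$ for a finite $p$-local spectrum of type $m$, and $T(m)$ for its telescope.

**Definition.** A spectrum $X$ *satisfies* $\mathrm{LQ}_m$ if $F(m+1)\otimes X$ is bounded above.

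These spectra form a thick subcategory. By the thick subcategory theorem, the condition is independent of $F(m+1)$ and implies $\mathrm{LQ}_{m+1}$. It says that
$$V_*X\longrightarrow v_m^{-1}V_*X$$
is an isomorphism in high degrees for $V$ finite of type $m$. It also implies that the fibre $Z$ of $X_{(p)}\to L_m^fX$ is bounded above. Indeed, $T(i)\otimes Z=0$ for $i\le m$, so descending induction shows that each $F(i)\otimes Z$ is bounded above.

The classical Lichtenbaum–Quillen conjecture, proved by Voevodsky and Rost, gives $\mathrm{LQ}_1$ for $K(\mathbb Z)$, $K(\mathbb Q)$ and $K(\mathbb Q_p)$; see [CM]. Waldhausen [Wa] proposed to study $K(S)$ through the tower
$$\cdots\to K(L_2S)\to K(L_1S)\to K(\mathbb Q).$$
Ausoni and Rognes conjectured that $K(B)$ satisfies $\mathrm{LQ}_{n+1}$ for suitably finite $K(n)$-local $\mathbb E_\infty$-rings $B$ [AR08, Conjecture 4.3].

### Previous results

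At height one and $p\ge5$, the property follows from the computations of Ausoni–Rognes for the Adams summand [AR02] and of Ausoni for $ku$ [Au]. It passes to $KU$ by [BM]. Small primes and $ko$ are treated in [HRW, AKAR]. For the $K(1)$-local sphere and related fixed points of $\mathbb Z$-actions, see [Le, BHLS].

At arbitrary height, Hahn and Wilson proved the property for $BP\langle n\rangle$ [HW]; see also [AK], and [AKHW] for Morava K-theory. This does not directly give the periodic commutative case, because the expected localization sequence for $E(n)$ fails when $n\ge2$ [ABG].

For $E_n$, $L_nS$ and $L_{K(n)}S$, the *height* of K-theory is known to be exactly $n+1$ [CMNN, Yu]. That does not imply periodicity in any range of degrees. I know of no earlier proof of the Lichtenbaum–Quillen property for these rings at any height $n\ge2$.

### Results

Let $\mathbb G_n=\mathbb G_n^0\rtimes\mathrm{Gal}(\mathbb F_{p^n}/\mathbb F_p)$ be the extended Morava stabilizer group.

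**Theorem A.** *Let $n\ge1$.*

1. *For every prime $p$ and every Lubin–Tate spectrum $E_n$ of height $n$ over a perfect field, $K(E_n)$ satisfies $\mathrm{LQ}_{n+1}$. At every prime, $K(\mathrm{tmf})$ satisfies $\mathrm{LQ}_3$.*
2. *Let $G\subset\mathbb G_n$ be an open subgroup such that $G\cap\mathbb G_n^0$ has no element of order $p$. The K-theory of the category of compact $K(n)$-local $E_n^{hG}$-modules satisfies $\mathrm{LQ}_{n+1}$. In particular, $K(\mathrm{Sp}_{K(n)}^\omega)$ does so if $p-1\nmid n$.*
3. *If $p>n+1$, then $K(L_nS)$ satisfies $\mathrm{LQ}_{n+1}$. Thus*
$$K(L_nS)_{(p)}\longrightarrow L_{n+1}^fK(L_nS)$$
*is an isomorphism on homotopy groups in all sufficiently high degrees.*
4. *If $p\ge5$, then $K(L_{K(2)}S)$ satisfies $\mathrm{LQ}_3$.*

The indices in (1), (3) and (4) cannot be lowered, by [Yu].

Hahn and Wilson deduce the Lichtenbaum–Quillen property from two inputs: the Segal conjecture, and a "canonical vanishing" statement that they prove by computation. We show that the second input is automatic.

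**Theorem B.** *Let $n\ge0$, and let $R$ be a connective $\mathbb E_\infty$-ring satisfying $\mathrm{LQ}_n$. Let $M$ be a bounded below $\mathrm{THH}(R)$-module in cyclotomic spectra. If the fibre of $\varphi\colon M\to M^{tC_p}$ satisfies $\mathrm{LQ}_{n+1}$, then so does $\mathrm{TC}(M)$.*

No finite type, evenness or orientation hypothesis is made. We will apply the theorem to $R=\tau_{\ge0}L_n^fS$.

We verify the Segal conjecture by dévissage on bimodules. For commutative rings this gives the following result, which includes $ku$ at every prime.

**Theorem C.** *Let $R$ be a connective $\mathbb E_\infty$-ring satisfying $\mathrm{LQ}_n$, where $n\ge0$. Suppose that:*

- *$R_0=\pi_0R$ is a $p$-torsion-free excellent regular noetherian ring of finite dimension, and $R_0/p$ is finite over its subring of $p$-th powers;*
- *each $\pi_iR$ is a finitely generated $R_0$-module, and $R_0$ is a perfect $R$-module.*

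*Then $\mathrm{TC}(R)$ and the fibre of $K(R)\to K(R_0)$ satisfy $\mathrm{LQ}_{n+1}$.*

We do not treat subgroups with $p$-torsion in $\mathbb G_n^0$. Nor do we settle the conjecture for perfect modules over $L_{K(n)}S$ when $n\ge3$. For $p-1\nmid n$, Theorem A(2) and sequence (6.1) show that this case is equivalent to $\mathrm{LQ}_{n+1}$ for $K(L_{n-1}L_{K(n)}S)$.

### Conventions and cited tools

K-theory is nonconnective, $\mathbb T$ is the circle group, and group actions are Borel. Modules are left modules unless stated otherwise. A spectrum is *bounded* if it is bounded above and below. We use the following results.

**(NS)** For a bounded below $p$-complete cyclotomic spectrum $M$, the $p$-completion of $\mathrm{TC}(M)$ is the fibre of
$$\varphi^{h\mathbb T}-\mathrm{can}\colon M^{h\mathbb T}\to(M^{tC_p})^{h\mathbb T},$$
and $\mathrm{can}$ factors through $M^{t\mathbb T}$. For any $C_p$-spectrum $Z$, one has $Z^{tC_p}\simeq\lim_j(\tau_{\le j}Z)^{tC_p}$. Finally, $\pi_*\mathrm{THH}(\mathbb F_p)=\mathbb F_p[\mu]$ with $|\mu|=2$, and its Frobenius is the localization inverting $\mu$. The class $\mu$ has a lift to homotopy fixed points whose canonical image in $\mathrm{THH}(\mathbb F_p)^{tC_p}$ is zero. See [NS, Corollary 1.5, Lemma I.2.6, §IV.4].

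**(DGM)** The localizing invariant $K^{\mathrm{inv}}=\mathrm{fib}(K\to\mathrm{TC})$ satisfies $K^{\mathrm{inv}}(B)\simeq K^{\mathrm{inv}}(\pi_0B)$ for connective $\mathbb E_1$-rings $B$ [DGM].

**(CMNN)** If $R$ is an $\mathbb E_\infty$-ring with $T(i)\otimes R=0$, then $T(i+1)\otimes K(R)=0$ [CMNN, Theorem A].

**(LT)** Given a pullback of $\mathbb E_1$-rings $B=B_1\times_DB_2$, one can naturally replace $D$ by a ring $C$ mapping to $D$, so that every localizing invariant sends the new square to a pullback. The underlying $(B_1,B_2)$-bimodule of $C$ is $B_1\otimes_BB_2$ [LT].

## 2. The Segal conjecture implies Lichtenbaum–Quillen

We construct a transfer class whose Frobenius is invertible. Classes of this kind occur as "Bökstedt classes" in [BHLS]. Here we obtain one from the Steenrod algebra alone.

Write $H_*V=\pi_*(\mathbb F_p\otimes V)$. The Steenrod algebra $\mathcal A$ acts through the factor $\mathbb F_p$ and lowers degrees. Let $\mathcal A(k)$ be the usual finite sub-Hopf algebra, which contains the Milnor primitives $Q_0,\dots,Q_k$. A class is *$\mathcal A(k)$-invariant* if the augmentation ideal of $\mathcal A(k)$ kills it.

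The first lemma adapts an argument of Mahowald–Rezk [MR] to spectra that need not have finite type.

**Lemma 2.1.** *Let $R$ be a connective spectrum satisfying $\mathrm{LQ}_n$, with $\pi_0R=\mathbb Z$. There is a $k$ with the following property. If $V$ is finite and $p$-local and $H_*V$ is free over $\mathcal A(k)$, then every $\mathcal A(k)$-invariant class lies in the image of $\pi_*(V\otimes R)\to H_*V$.*

*Proof.* Call an $\mathcal A_*$-comodule *tame* if it has the form $\mathcal A_*\square_{\mathcal A(k)_*}N$ for some $k$ and some $N$ concentrated in finitely many degrees. One may always increase $k$.

A map between two such comodules is adjoint to an $\mathcal A(k)_*$-comodule map $\mathcal A_*\square_{\mathcal A(k)_*}N\to N'$. For $l\gg k$, the surjection from the source to $\mathcal A(l)_*\square_{\mathcal A(k)_*}N$ is bijective in all degrees where $N'$ is nonzero. The original map is therefore coinduced from $\mathcal A(l)_*$. Coinduction is exact, so tame comodules are closed under kernels and cokernels.

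It follows that a comodule is tame exactly when it is the kernel of a map $\mathcal A_*\otimes W_0\to\mathcal A_*\otimes W_1$ with both graded vector spaces $W_i$ bounded. By the horseshoe lemma, tame comodules are closed under extensions. They are thus also closed under tensoring with finite comodules.

Put $H=H_*F(n+1)$, shifted so that its lowest degree is zero. The spectrum $R\otimes F(n+1)$ is a finite extension of shifts of Eilenberg–Mac Lane spectra of $\mathbb F_p$-vector spaces. Hence $H_*R\otimes H$ is tame. A nonzero class of degree zero in $H$ gives an exact sequence
$$0\to H_*R\to H_*R\otimes H\to H_*R\otimes(H/\mathbb F_p)\otimes H.$$
So $H_*R\cong\mathcal A_*\square_{\mathcal A(k)_*}N$ for some $k$ and $N$.

The lowest degree part of $N$ is $\mathbb F_p$. Its inclusion gives comodule maps
$$\mathcal A_*\square_{\mathcal A(k)_*}\mathbb F_p\to H_*R\to\mathcal A_*.$$
The composite is the standard inclusion, since a comodule map to $\mathcal A_*$ is determined in degree zero. Tensor with $H_*V$ and take primitives. We find that every $\mathcal A(k)$-invariant class of $H_*V$ lifts to a primitive of $H_*(V\otimes R)$.

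The Adams spectral sequence of $V\otimes R$ has $E_2$-term $\mathrm{Ext}_{\mathcal A(k)_*}(\mathbb F_p,H_*V\otimes N)$. By freeness, this is concentrated on the zero line. Freeness also makes $V$ rationally trivial, so $V\otimes R$ is bounded below and $p$-complete. Every primitive therefore comes from homotopy. ∎

For a $\mathbb T$-spectrum $X$, let $\mathrm{tr}$ be the transfer $\Sigma X\to\Sigma X_{h\mathbb T}\to X^{h\mathbb T}$. Let $\sigma\colon\Sigma X\to X$ be its composite with the forgetful map. Up to a sign and a multiple of $\eta$, this is Connes' operator. For a finite ring spectrum $V$ we have
$$\pi_*(V\otimes\mathrm{THH}(\mathbb F_p))=(H_*V)[\mu].$$

**Lemma 2.2.** *For every $k$ there are a nonzero finite $p$-local $\mathbb E_1$-ring $V$, with $H_*V$ free over $\mathcal A(k)$, and an $\mathcal A(k)$-invariant class $w\in H_*V$, such that $\sigma w$ is a unit in $(H_*V)[\mu^{\pm1}]$.*

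*Proof.* The components of
$$\mathbb F_p\to\mathrm{THH}(\mathbb F_p)\xrightarrow{\ \sigma\ }\Sigma^{-1}\mathrm{THH}(\mathbb F_p)\simeq\bigoplus_{j\ge0}\Sigma^{2j-1}\mathbb F_p$$
are derivations. They are therefore primitive elements of $\mathcal A$ of odd degree, that is, multiples of the $Q_i$. Thus for $w\in H_*V$,
$$\sigma w=\sum_{i\ge0}c_i\,Q_i(w)\,\mu^{p^i},\qquad c_i\in\mathbb F_p.\tag{2.1}$$

Each $c_i$ is nonzero. Indeed, Bökstedt's calculation gives
$$H_*\mathrm{THH}(\mathbb F_p)=\mathcal A_*[\sigma\bar\tau_0],\qquad\sigma\bar\tau_i=\pm(\sigma\bar\tau_0)^{p^i},$$
with $\bar\xi_{i+1}$ in place of $\bar\tau_i$ when $p=2$; see [AnR, §5]. The $\mathbb F_p$-action defines a ring surjection $H_*\mathrm{THH}(\mathbb F_p)\to\mathbb F_p[\mu]$. It must send $\sigma\bar\tau_i$ to a nonzero multiple of $\mu^{p^i}$.

Put $m=k+1$. By Mitchell [Mi], there is a nonzero finite $p$-local $F$ with $H_*F$ free over $\mathcal A(m)$. Let $V=\mathrm{End}(F)$. Then $H_*V=\mathrm{End}(H_*F)$ with the conjugation action, and this is free over $\mathcal A(k)$.

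The element $Q_m$ is central in $\mathcal A(m)$, in the graded sense. Hence $E(Q_m)\otimes\mathcal A(k)$ is a sub-Hopf algebra, and $H_*F$ is free over it. Write $H_*F=E(Q_m)\otimes N$ with $N$ an $\mathcal A(k)$-module, and let
$$w=\frac{\partial}{\partial Q_m}\otimes\mathrm{id}_N.$$
This class is $\mathcal A(k)$-invariant, has degree $2p^m-1$, and satisfies $Q_m(w)=1$.

For $i<m$ we have $Q_i(w)=0$. For $i>m$, the endomorphism $Q_i(w)$ strictly lowers degrees in the finite-dimensional space $H_*F$. By (2.1), $\sigma w$ is the sum of the central unit $c_m\mu^{p^m}$ and a nilpotent element. ∎

**Proposition 2.3.** *Let $R$ be as in Theorem B, and give $Y=\mathrm{THH}(R)^{tC_p}$ its residual circle action. Then $F(n+2)\otimes Y^{t\mathbb T}=0$.*

*Proof.* The ring $R\times_{\pi_0R}\mathbb Z$ satisfies $\mathrm{LQ}_n$ and maps to $R$. We may therefore assume that $\pi_0R=\mathbb Z$. Put $X=\mathrm{THH}(R)$.

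Choose $k$, $V$ and $w$ by the two lemmas. Lift $w$ to $\pi_*(V\otimes R)$, and let $\epsilon$ be the image of this lift in $\pi_*(V\otimes X)$. Set
$$z=\varphi(\mathrm{tr}\,\epsilon)\in\pi_*(V\otimes Y)^{h\mathbb T}.$$
As $\varphi$ is equivariant, $z$ is a transfer. It therefore maps to zero in $\pi_*(V\otimes Y)^{t\mathbb T}$.

The underlying class of $z$ is $y=\varphi(\sigma\epsilon)\in\pi_*(V\otimes Y)$. Its image in $\pi_*(V\otimes\mathrm{THH}(\mathbb F_p)^{tC_p})$ is the unit $\varphi(\sigma w)$. So its image in $\pi_*(V\otimes\mathbb F_p^{tC_p})$ is a unit too.

Consider the Postnikov tower of $X$ as an equivariant $X$-module. Each layer is a module over $\pi_0X=\mathbb Z$, so its cofibre by $p$ is a module over $\mathbb F_p$. Multiplication by $y$ on $V\otimes(\pi_jX)^{tC_p}$ is therefore an equivalence modulo $p$. It is then an equivalence, since a power of $p$ kills $V$. Passing to the limit by (NS), multiplication by $y$ is an equivalence on $V\otimes Y$.

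Thus multiplication by $z$ is an equivalence on $(V\otimes Y)^{h\mathbb T}$. Since $z$ vanishes in the Tate construction, $V\otimes Y^{t\mathbb T}=0$.

It remains to lower the type of $V$. For $i\ge n+1$ we have $T(i)\otimes R=0$. There are ring maps
$$K(R)\to X^{h\mathbb T}\to Y^{h\mathbb T}\to Y^{t\mathbb T},$$
so (CMNN) gives $T(i)\otimes Y^{t\mathbb T}=0$ for $i\ge n+2$. A spectrum killed by both $F(i+1)$ and $T(i)$ is killed by $F(i)$. Descending induction finishes the proof. ∎

**Proof of Theorem B.** Let $W=\mathrm{End}(F(n+2))$, and let $a\colon S^0\to S^{\mathbb C}$ be the Euler class of the standard representation of $\mathbb T$. Proposition 2.3 gives
$$0=(W\otimes Y)^{t\mathbb T}=\operatorname*{colim}_N\,(S^{N\mathbb C}\otimes W\otimes Y)^{h\mathbb T}.$$
So some $a^N$ kills the unit. It follows that $a^N\colon Z\to S^{N\mathbb C}\otimes Z$ is equivariantly null for every equivariant $W\otimes Y$-module $Z$.

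Put $M'=W\otimes M$ and $Z=(M')^{tC_p}$. By hypothesis, $\varphi\colon M'\to Z$ has bounded above fibre. Hence
$$(S^{N\mathbb C}\otimes M')^{h\mathbb T}\to(S^{N\mathbb C}\otimes Z)^{h\mathbb T}$$
is injective on homotopy in high degrees. By naturality of $a^N$, the map
$$a^N\colon(M')^{h\mathbb T}\to(S^{N\mathbb C}\otimes M')^{h\mathbb T}$$
is zero in high degrees. The map $\mathrm{can}$ factors through it, so it too is zero in high degrees.

On the other hand, $\varphi^{h\mathbb T}$ is an isomorphism in high degrees. By (NS), $W\otimes\mathrm{TC}(M)$ is bounded above. ∎

## 3. The Frobenius with coefficients

Let $B$ be an $\mathbb E_1$-ring and $M$ a $B$-bimodule. Krause, McCandless and Nikolaus [KMN, Theorems D and E] construct a map, natural in the pair $(B,M)$,
$$\varphi\colon\mathrm{THH}(B;M)\to\mathrm{THH}(B;M^{\otimes_Bp})^{tC_p}.$$
For $M=B$ it is the cyclotomic Frobenius. Write $\Phi_B(M)$ for its fibre. Our use of it is in the spirit of Kaledin's noncommutative Cartier isomorphism.

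**Lemma 3.1.**

1. *The functor $\Phi_B$ is exact.*
2. *Let $B\to B'$ be a ring map. For a $(B',B)$-bimodule $M$, one has $\Phi_B(M)\simeq\Phi_{B'}(M\otimes_BB')$. For a $(B,B')$-bimodule $M$, one has $\Phi_B(M)\simeq\Phi_{B'}(B'\otimes_BM)$.*
3. *If $M$ is a bounded $\mathbb F_p$-bimodule spectrum in degrees $\le b$, then $\Phi_{\mathbb F_p}(M)$ lies in degrees $\le b-3$.*

*Proof.* (1) The functor $\mathrm{THH}(B;M_1\otimes_B\cdots\otimes_BM_p)$ is cyclically invariant and exact in each variable. A cofibre sequence $M'\to M\to M''$ thus gives a finite equivariant filtration of $\mathrm{THH}(B;M^{\otimes_Bp})$. Its extreme quotients are the values on $M'$ and $M''$. The other quotients are induced from the trivial group, so their Tate constructions vanish. This is the argument of [NS, Proposition III.1.1].

(2) Consider the map of pairs $(B,M)\to(B',M\otimes_BB')$. We have
$$(M\otimes_BB')^{\otimes_{B'}j}\simeq M^{\otimes_Bj}\otimes_BB'.$$
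By cyclic invariance, the map of pairs induces an equivalence on THH with coefficients in the $j$-th tensor power. Take $j=1$ and $j=p$. The other assertion is symmetric.

(3) By (1), we may assume that $M=\bigoplus_I\mathbb F_p$ is discrete. Put $X=\mathrm{THH}(\mathbb F_p)$. By naturality, $\varphi$ factors as
$$\bigoplus_IX\to\bigoplus_IX^{tC_p}\to\Big(\bigoplus_IX\Big)^{tC_p}\to\mathrm{THH}(\mathbb F_p;M^{\otimes_{\mathbb F_p}p})^{tC_p}.$$
The fibre of the first map lies in degrees $\le-3$.

The second map is $X^{tC_p}$-linear. Modulo the equivariant lift of $\mu$, it becomes the equivalence $\bigoplus_I\mathbb F_p^{tC_p}\to(\bigoplus_I\mathbb F_p)^{tC_p}$. That lift is zero in $\pi_2X^{tC_p}$. It thus acts both invertibly and as zero on the cofibre, so the cofibre vanishes.

The third map comes from the diagonal $I\to I^p$, whose complement is a free $C_p$-set. Before taking Tate constructions, its cofibre is connective and has free $\mathbb F_p[C_p]$-modules as homotopy groups. By (NS), the third map is an equivalence too. ∎

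**Example.** The homotopy of $V(1)\otimes ku$ ends in degree $2p-4$, and that of $\mathbb F_p\otimes_{ku}\mathbb F_p$ ends in degree $4$. Lemma 3.1 places $V(1)\otimes\Phi_{ku}(ku)$ in degrees $\le2p-3$. This recovers exactly the $(2p-2)$-coconnectivity of the Frobenius computed in [Au, §6].

## 4. Regular ring spectra

**Proof of Theorem C.** Regard modules over a commutative ring as symmetric bimodules. By Mathew's Segal conjecture for regular rings [Ma, Corollary 5.3], $\Phi_{R_0}(R_0)/p$ is bounded above.

The bimodule $R_0\otimes_RR_0$ is bounded, and its homotopy groups are finitely generated symmetric $R_0$-bimodules. As $R_0$ is regular, it lies in the thick subcategory generated by the bimodule $R_0$. By Lemma 3.1,
$$\Phi_R(R_0)/p\simeq\Phi_{R_0}(R_0\otimes_RR_0)/p$$
is bounded above.

The $R$-module $F(n+1)\otimes R$ is bounded and has finitely generated homotopy groups. It therefore lies in the thick subcategory generated by $R_0$. Thus $(F(n+1)/p)\otimes\Phi_R(R)$ is bounded above. Since $F(n+1)/p$ has type $n+1$, Theorem B applies to $\mathrm{THH}(R)$.

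The same argument applies to $R_0$. The assertion about K-theory follows from (DGM). ∎

**Proof of Theorem A(1).** Let $e=\tau_{\ge0}E_n$. Then $\pi_*e=\mathcal O[u]$, where $|u|=2$ and $\mathcal O=W(k)[[u_1,\dots,u_{n-1}]]$. The $e$-module $\mathcal O=e/u$ is perfect. Since $F(n+1)\otimes E_n=0$ and $\tau_{<0}E_n$ is bounded above, $e$ satisfies $\mathrm{LQ}_n$. So Theorem C applies to $e$ and to $\mathcal O$.

The ring $\mathcal O$ is $p$-complete, and $\mathcal O/p$ has finite dimension and is finite over its $p$-th powers. Hence $K(\mathcal O)/p\to\mathrm{TC}(\mathcal O)/p$ is an equivalence in high degrees [CMM, Theorem C]. It follows that $K(\mathcal O)$ and $K(e)$ satisfy $\mathrm{LQ}_{n+1}$. The localization sequence of [BM, BaL],
$$K(\mathcal O)\to K(e)\to K(E_n),$$
needed here only in positive degrees, gives the result for $E_n$.

The ring $\mathrm{tmf}$ has finitely generated homotopy groups and has fp-type $2$ at every prime, so it satisfies $\mathrm{LQ}_2$. Its $\pi_0$ is $\mathbb Z$, which is a perfect $\mathrm{tmf}$-module [BaL]. Apply Theorem C and the classical result for $K(\mathbb Z)$. ∎

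## 5. Categories with a regular cogenerator

To reach the local spheres, we use the connective cover of the ring of stable operations on $E_n$. We isolate the properties that are needed.

Call an ordinary ring $A$, with Jacobson radical $J$, *compact regular* if:

- **(A1)** $A$ is left and right noetherian and $p$-torsion-free, $p\in J$, the ring $A/J$ is finite, and $A=\lim A/J^j$.
- **(A2)** $\bar A=A/p$ has finite global dimension.
- **(A3)** $\mathrm{Ext}^s_A(N,A)$ is finite for every finite module $N$ and every $s$.

Here a *finite* module is one of finite cardinality. By change of rings, $A$ also has finite global dimension. Let $d\ge1$ bound the global dimensions of $A$ and $\bar A$.

**Theorem 5.1.** *Let $\mathcal M$ be a compactly generated stable $\infty$-category and let $E\in\mathcal M$. Put $\Omega=\mathrm{End}(E)$ and $h(X)=\mathrm{map}(X,E)$. Assume that:*

- *(a) $h(X)=0$ implies $X=0$;*
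- *(b) $h(X)$ has finite homotopy groups when $X$ is compact;*
- *(c) $\Omega$ is $L_n^f$-local, $\pi_*\Omega$ is even and has a unit $u$ of degree $2$, and $A=\pi_0\Omega$ is compact regular.*

*Then $K(\mathcal M^\omega)$ satisfies $\mathrm{LQ}_{n+1}$.*

Put $\Lambda=\tau_{\ge0}\Omega$. The rings $\pi_*\Lambda$ and $\pi_*\Omega$ are skew polynomial and skew Laurent rings over $A$, so they are noetherian of finite global dimension. A module over $\Lambda$ or $\Omega$ is therefore perfect exactly when its homotopy is finitely generated over the homotopy ring.

A superscript "fin" denotes the subcategory of modules whose homotopy groups are finite in each degree. Put $\mathcal C=\mathrm{Perf}(\Lambda)^{\mathrm{fin}}$. An $A$-module is *torsion* if it is a union of finite submodules. A $\Lambda$-module is *torsion* if its homotopy groups are.

### 5.1. A connective model

**Lemma 5.2.** *Let $X=\operatorname{colim}X_\alpha$ be a filtered colimit of compact objects of $\mathcal M$, and suppose that $N=h(X)$ is perfect over $\Omega$. Put $N_\alpha=h(X_\alpha)$. For every torsion $\Lambda$-module $T$, the map*
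$$\operatorname*{colim}_\alpha\,\mathrm{map}_\Lambda(\tau_{\ge0}N_\alpha,T)\to\mathrm{map}_\Lambda(\tau_{\ge0}N,T)$$
*is an equivalence.*

*Proof.* Finitely generated $A$-modules are profinite in their $J$-adic topologies, and all maps between them are continuous. The Pontryagin dual $A^\vee$ is a torsion module. It is injective by Baer's criterion, since $\mathrm{Hom}_A(-,A^\vee)$ is Pontryagin duality on finitely generated modules.

A torsion module has essential socle, so it embeds in a direct sum of copies of $A^\vee$. Such a sum is injective because $A$ is noetherian. Torsion modules thus have injective resolutions by torsion modules. Consequently,
$$\operatorname*{colim}_j\mathrm{Ext}_A^s(M/J^jM,M')\cong\mathrm{Ext}_A^s(M,M')\tag{5.1}$$
for $M$ finitely generated and $M'$ torsion.

Cofiltered systems of finite groups have no higher limits, so $\pi_iN=\lim\pi_iN_\alpha$. This is a continuous bijection of profinite modules, hence a homeomorphism. The pro-systems $\{\pi_iN/J^j\pi_iN\}$ and $\{\pi_iN_\alpha\}$ are therefore isomorphic.

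For every $\Omega$-module $N'$ we have $\pi_*\tau_{\ge0}N'=\pi_*\Lambda\otimes_A(\pi_0N'\oplus\pi_1N')$. For any $\Lambda$-module $T'$, the universal coefficient spectral sequence thus takes the form
$$\mathrm{Ext}_A^s(\pi_iN',\pi_jT')\Longrightarrow\pi_{j-i-s}\,\mathrm{map}_\Lambda(\tau_{\ge0}N',T'),\tag{5.2}$$
with $i\in\{0,1\}$ and $0\le s\le d$. The filtration is uniformly finite, so (5.1) proves the lemma. ∎

**Lemma 5.3.** *The functor $h$ gives an equivalence $(\mathcal M^\omega)^{\mathrm{op}}\simeq\mathrm{Perf}(\Omega)^{\mathrm{fin}}$. If $\mathcal T\subset\mathcal C$ is the subcategory of bounded modules, then $\mathcal C/\mathcal T\simeq\mathrm{Perf}(\Omega)^{\mathrm{fin}}$.*

*Proof.* The map $\mathrm{map}(X,X')\to\mathrm{map}_\Omega(hX',hX)$ is an equivalence whenever $X'$ lies in the thick subcategory generated by $E$. In particular, $h$ identifies the opposite of that subcategory with $\mathrm{Perf}(\Omega)$.

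If $X$ is compact, then $hX$ is perfect by (b). So there are an $X'$ in that subcategory and a map $X\to X'$ inverted by $h$. It is an equivalence by (a). Thus $h$ is fully faithful on compact objects.

Conversely, write $N\in\mathrm{Perf}(\Omega)^{\mathrm{fin}}$ as $h(X)$, and apply Lemma 5.2 with $T=N$. Since $\Omega\otimes_\Lambda\tau_{\ge0}N'\simeq N'$ for all $\Omega$-modules $N'$, the identity of $N$ factors through some $N_\alpha$. So $N$ is in the essential image.

Now let $P\in\mathcal C$. Finite generation shows that $u$ acts bijectively on $\pi_*P$ in high degrees. Hence $\Omega\otimes_\Lambda P$ has finite homotopy groups, and the fibre $Z$ of $P\to\Omega\otimes_\Lambda P$ is bounded above. It follows that $Z=\operatorname{colim}_j\tau_{\ge-j}Z$ lies in $\mathrm{Ind}(\mathcal T)$. Since $\Omega$-modules are right orthogonal to $\mathcal T$, the functor $\mathcal C/\mathcal T\to\mathrm{Perf}(\Omega)^{\mathrm{fin}}$ is fully faithful. Connective covers show that it is essentially surjective. ∎

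Let $B$ be an $\mathbb E_1$-ring under $\Lambda$. Let $\mathcal C(B)\subset\mathrm{Perf}(B)$ be the thick subcategory generated by $B\otimes_\Lambda\mathcal C$. Finite localization gives an exact sequence of categories
$$\mathcal C(B)\to\mathrm{Perf}(B)\to\mathrm{Perf}(L_B).$$
Here $L_B$ is the initial ring under $B$ for which base change kills $\mathcal C(B)$, and $L_B\otimes_BL_B\simeq L_B$. Let $\Gamma_B$ be the bimodule $\mathrm{fib}(B\to L_B)$. Write $L=L_\Lambda$ and $\Gamma=\Gamma_\Lambda$.

**Lemma 5.4.**

1. *A $\Lambda$-module $N$ is torsion if and only if $L\otimes_\Lambda N=0$.*
2. *If $N$ lies in degrees $[a,b]$, with $b\le\infty$, then $\Gamma\otimes_\Lambda N$ lies in degrees $[a-d-1,b]$.*
3. *The homotopy groups of $\Gamma$ and $\Gamma\otimes_\Lambda A$ are torsion both as left and as right $A$-modules.*

*Proof.* Write $E$ as a filtered colimit of compact objects $X_\alpha$, and put $P_\alpha=\tau_{\ge0}h(X_\alpha)\in\mathcal C$. Define
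$$\gamma(N)=\operatorname*{colim}_\alpha\mathrm{map}_\Lambda(P_\alpha,N).$$
By Lemma 5.2, the natural map $\gamma(N)\to N$ is an equivalence for torsion $N$.

The module $\Gamma\otimes_\Lambda N$ lies in $\mathrm{Ind}(\mathcal C)$, so it is torsion. Also $\gamma(L\otimes_\Lambda N)=0$. Hence
$$\gamma(N)\simeq\gamma(\Gamma\otimes_\Lambda N)\simeq\Gamma\otimes_\Lambda N,$$
naturally and compatibly with the maps to $N$. This proves (1), and (5.2) proves (2).

For $N=\Lambda$ or $N=A$, the right $A$-modules $\pi_i\mathrm{map}_\Lambda(P_\alpha,N)$ are finite, by (A3) and (5.2). Their colimits are right torsion, which completes (3). ∎

Call a ring $B$ under $\Lambda$ *admissible* if it is connective, $A\to\pi_0B$ is an isomorphism, and each $\pi_iB$ is a finitely generated right $A$-module. For such $B$, we have an equivalence of $(\Lambda,B)$-bimodules
$$L\otimes_\Lambda B\simeq L_B.\tag{5.3}$$
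Indeed, as a right $\Lambda$-module, $B$ has a cell structure with finitely many cells in each dimension. So $B\otimes_\Lambda P$ has finite homotopy groups for $P\in\mathcal C$, and $\Gamma_B$ is a torsion $\Lambda$-module. By adjunction, $L_B$ is right orthogonal to $\mathcal C$. These two facts give (5.3).

In particular, $\mathcal C(A)=\mathrm{Perf}(A)^{\mathrm{fin}}$.

### 5.2. Topological cyclic homology

**Proposition 5.5.** *For $B=\Lambda$ and $B=A$, the spectrum $\mathrm{TC}(\mathcal C(B))$ satisfies $\mathrm{LQ}_{n+1}$.*

*Proof.* The map $B\to L_B$ is a map of algebras over $R=\tau_{\ge0}L_n^fS$. This ring satisfies $\mathrm{LQ}_n$, because $F(n+1)\otimes L_n^fS=0$. The spectrum
$$\mathrm{THH}(\mathcal C(B))=\mathrm{fib}\big(\mathrm{THH}(B)\to\mathrm{THH}(L_B)\big)$$
is thus a cyclotomic $\mathrm{THH}(R)$-module.

Since $L_B\otimes_BL_B\simeq L_B$, its underlying spectrum is $\mathrm{THH}(B;\Gamma_B)$. This is bounded below by Lemma 5.4. By Lemma 3.1(1) and (2), the fibre of its Frobenius is $\Phi_B(\Gamma_B)$. In view of Theorem B, it suffices to show that $\Phi_B(F(n+1)\otimes\Gamma_B)$ is bounded above.

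The module $F(n+1)\otimes B$ is bounded; for $B=\Lambda$ this follows from $F(n+1)\otimes\Omega=0$. By Lemma 5.4 and (5.3), the bimodule $F(n+1)\otimes\Gamma_B$ is bounded as well. Its homotopy groups are torsion on both sides and are killed by a power of $p$. By exactness, we need only bound $\Phi_B(M)$ for a discrete $\bar A$-bimodule $M$ that is torsion on both sides.

Such an $M$ is a union of finite sub-bimodules, and hence a transfinite extension of finite simple bimodules. The algebra $(A/J)\otimes_{\mathbb F_p}(A/J)^{\mathrm{op}}$ is semisimple. So each finite simple bimodule is a summand of $A/J\otimes_{\mathbb F_p}A/J$, which has projective dimension at most $2d$ over $\bar A\otimes_{\mathbb F_p}\bar A^{\mathrm{op}}$. By Auslander's lemma on transfinite extensions, $M$ has projective dimension at most $2d$.

By exactness again, we may assume that $M$ is a free bimodule. Write $M=\bar A\otimes_{\mathbb F_p}Q$ with $Q$ a free right $\bar A$-module. Two applications of Lemma 3.1(2) give
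$$\Phi_B(M)\simeq\Phi_{\bar A}(\bar A\otimes_{\mathbb F_p}Q\otimes_B\bar A)\simeq\Phi_{\mathbb F_p}(Q\otimes_B\bar A).$$
Since $\bar A$ is perfect over $B$, the spectrum $Q\otimes_B\bar A$ is bounded. Lemma 3.1(3) finishes the proof. ∎

### 5.3. From TC to K-theory

The ring $L$ need not be connective, so (DGM) does not apply to it directly. General extensions of (DGM) beyond connective rings are due to Levy [Le] and Levy–Sosnilo [LS]. The latter paper also announces work of Levy expressing the K-theory of certain $K(n)$-local and $L_n$-local categories through TC. We prove the case we need directly, and claim no priority for this step.

**Proposition 5.6.** *The map $K^{\mathrm{inv}}(\mathcal C)\to K^{\mathrm{inv}}(\mathcal C(A))$ is an equivalence.*

*Proof.* Consider the following statement.

> $(*_c)$ For every admissible $B$, the map $K^{\mathrm{inv}}(L_B)\to K^{\mathrm{inv}}(L_{\tau_{\le c}B})$ is an equivalence.

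The proposition follows from $(*_0)$ for $B=\Lambda$ and (DGM). We prove $(*_c)$ by descending induction.

*The case $c\ge d$.* Put $B'=\tau_{\le c}B$ and $B''=L_B\times_{L_{B'}}B'$. The fibre of $B''\to B'$ is $L\otimes_\Lambda\tau_{>c}B$, which is $1$-connective by Lemma 5.4. So $B''$ is connective with $\pi_0B''=A$, and $K^{\mathrm{inv}}(B'')\simeq K^{\mathrm{inv}}(B')$.

The fibre of $B''\to L_B$ is the torsion module $\Gamma_{B'}$. Hence $L_B\simeq L\otimes_\Lambda B''$, and
$$L_B\otimes_{B''}B'\simeq L\otimes_\Lambda B'\simeq L_{B'}.$$
By (LT), $K^{\mathrm{inv}}$ sends the square defining $B''$ to a pullback. This gives $(*_c)$.

*The step from $c\ge1$ to $c-1$.* By $(*_c)$, we may assume that $B$ is $c$-truncated. It is then a square-zero extension of $B'=\tau_{\le c-1}B$ [HA, §7.4.1]. Thus
$$B=B'\times_DB',\qquad D=B'\oplus\Sigma^{c+1}\pi_cB.$$
All these rings are admissible.

Let $C$ be the ring supplied by (LT), with underlying bimodule $B'\otimes_BB'$. The right $B$-module $B'$ has a cell structure with finitely many cells in each dimension, so $C$ is admissible. Each map $B'\to C$ has $(c+1)$-connective cofibre. As $\pi_cB'=0$, it identifies $B'$ with $\tau_{\le c}C$. Therefore $(*_c)$ gives
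$$K^{\mathrm{inv}}(L_{B'})\simeq K^{\mathrm{inv}}(L_C).\tag{5.4}$$

By (5.3), we also have a pullback $L_B=L_{B'}\times_{L_D}L_{B'}$. Let $C'$ be the ring that (LT) attaches to it. The natural map $C\to C'$ factors through $L_C$. Using (5.3) again,
$$C'\simeq L_{B'}\otimes_{L_B}L_{B'}\simeq L_{B'}\otimes_BB'\simeq L\otimes_\Lambda C.$$
So $L_C\to C'$ is an equivalence. Now (LT) and (5.4) show that $K^{\mathrm{inv}}(L_B)\simeq K^{\mathrm{inv}}(L_{B'})$. ∎

**Proof of Theorem 5.1.** Both $\mathcal T$ and $\mathcal C(A)$ have bounded t-structures whose heart is the category of finite $A$-modules. By the theorem of the heart [Ba] and dévissage, both have connective K-theory $K(A/J)$. The ring $A/J$ is a product of matrix algebras over finite fields of characteristic $p$. By Quillen's computation, $K(\mathcal T)/p$ and $K(\mathcal C(A))/p$ are bounded above.

Proposition 5.6 gives
$$K(\mathcal C)\simeq K(\mathcal C(A))\times_{\mathrm{TC}(\mathcal C(A))}\mathrm{TC}(\mathcal C).$$
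By Proposition 5.5, $K(\mathcal C)$ satisfies $\mathrm{LQ}_{n+1}$. Lemma 5.3 and the invariance of K-theory under opposites give a cofibre sequence
$$K(\mathcal T)\to K(\mathcal C)\to K(\mathcal M^\omega),$$
and the theorem follows. ∎

## 6. The $K(n)$-local category and the local spheres

Let $E=E_n$ be the Lubin–Tate spectrum of the Honda formal group over $k=\mathbb F_{p^n}$. Put $\mathcal O=\pi_0E$ and $\bar{\mathcal O}=\mathcal O/p=k[[u_1,\dots,u_{n-1}]]$, and let $\mathfrak m$ be the maximal ideal of $\bar{\mathcal O}$.

**Lemma 6.1.** *For $G$ as in Theorem A(2), the completed twisted group ring $A=\mathcal O[[G]]$ is compact regular.*

*Proof.* The ring $A$ is profinite, $p$-complete and $p$-torsion-free. Put $G^0=G\cap\mathbb G_n^0$. Choose a uniform pro-$p$ subgroup $U\subset G^0$ that is open and normal in $G$ and acts trivially on $\bar{\mathcal O}/\mathfrak m^3$.

Filter $A'=\bar{\mathcal O}[[U]]=\bar{\mathcal O}\,\hat\otimes_k\,k[[U]]$ by the tensor product of the $\mathfrak m$-adic and augmentation filtrations. For $g\in U$ and $x\in\mathfrak m^i$, we have
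$$(g-1)x-x(g-1)=(g(x)-x)g,\qquad g(x)-x\in\mathfrak m^{i+2}.$$
So the filtration is multiplicative, with associated graded ring $\mathrm{gr}\,\bar{\mathcal O}\otimes_k\mathrm{gr}\,k[[U]]$. This is a polynomial ring over $k$ in finitely many variables [DDMS, Theorem 7.24].

Hence $A'$ is a complete local ring that is left and right noetherian. Moreover $\mathrm{Ext}^s_{A'}(k,A')$ is finite, since its associated graded is a subquotient of $\mathrm{Ext}^s_{\mathrm{gr}A'}(k,\mathrm{gr}A')$.

The ring $\bar A$ is a crossed product of $A'$ with the finite group $G/U$. So it is noetherian, and it is complete for the ideal of finite index generated by the maximal ideal of $A'$. Together with $p$-completeness, this gives (A1).

The crossed product structure also gives $\bar A\cong\mathrm{Hom}_{A'}(\bar A,A')$. For a finite $\bar A$-module $N$, change of rings then shows that
$$\mathrm{Ext}_A^{s+1}(N,A)\cong\mathrm{Ext}^s_{\bar A}(N,\bar A)\cong\mathrm{Ext}^s_{A'}(N,A')$$
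is finite. Also $\mathrm{Hom}_A(N,A)=0$. Dévissage gives (A3).

For (A2), let $M$ be a finitely generated $\bar A$-module. Let $M'$ be its $(n-1)$-st syzygy in a resolution by finitely generated free modules. Then $M'$ is projective as a profinite $\bar{\mathcal O}$-module, so a free resolution of $M'$ splits over $\bar{\mathcal O}$. For finite $N$, the $G$-module $\mathrm{Hom}^{\mathrm{cts}}_{\bar{\mathcal O}}(\bar A,N)$ is coinduced. Therefore
$$\mathrm{Ext}^s_{\bar A}(M',N)\cong H^s_{\mathrm{cts}}\big(G,\mathrm{Hom}^{\mathrm{cts}}_{\bar{\mathcal O}}(M',N)\big).$$

By the theorems of Lazard and Serre, $G^0$ has $p$-cohomological dimension $n^2$. The group $G/G^0$ acts faithfully on $k$, so it has no higher cohomology on semilinear $k$-modules. The displayed groups thus vanish for $s>n^2$. Taking $N$ simple, we see that the minimal projective resolution of $M$ has length at most $n^2+n-1$. ∎

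**Proof of Theorem A(2).** Let $B=E^{hG}$, and let $\mathcal M$ be the category of $K(n)$-local $B$-modules. It has the compact generator $B\otimes F(n)$. We apply Theorem 5.1 to $E\in\mathcal M$.

By [DH] and [Ro, §5.4],
$$L_{K(n)}(E\otimes B)\simeq\prod_{\mathbb G_n/G}E,\qquad\pi_*L_{K(n)}(E\otimes_BE)\cong C^0(G,E_*).$$
Dualizing the second formula gives $\pi_*\mathrm{End}_B(E)=E_*[[G]]$, as a subring of $\pi_*\mathrm{End}(E)=E_*[[\mathbb G_n]]$; see [Ho]. The ring $\mathrm{End}_B(E)$ is $K(n)$-local, so Lemma 6.1 gives (c).

By the first formula, the coinduced $B$-module $\mathrm{map}(B,E)$ is a finite sum of copies of $E$. If $\mathrm{map}_B(X,E)=0$, it follows that $E^*X=0$. Then $K(n)^*X=0$, so $X=0$. This is (a).

Finally, $h(B\otimes F(n))=\mathrm{map}(F(n),E)$ has finite homotopy groups, which gives (b).

The group $\mathbb G_n^0$ has an element of order $p$ exactly when $p-1\mid n$. Taking $G=\mathbb G_n$ gives the last assertion. ∎

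For an $L_n$-local ring $B$, let $\mathcal M_n(B)$ denote the category of $K(n)$-local $B$-modules. It depends only on $L_{K(n)}B$. Its compact objects form the thick subcategory generated by $B\otimes F(n)$. The functors $L_{n-1}$ and $L_{n-1}^f$ agree on $L_n$-local spectra [HS, §6]. We therefore have a cofibre sequence
$$K(\mathcal M_n(B)^\omega)\to K(B)\to K(L_{n-1}B).\tag{6.1}$$

**Proof of Theorem A(3).** If $p>n+1$, then $p-1$ divides none of $1,\dots,n$. Start from $\mathrm{LQ}_1$ for $K(L_0S)=K(\mathbb Q)$. Apply (6.1) and Theorem A(2) successively to $L_1S,\dots,L_nS$. ∎

**Proof of Theorem A(4).** Let $B=L_{K(2)}S$ with $p\ge5$. By (6.1), $K(B)$ is built from
$$K(\mathrm{Sp}_{K(2)}^\omega),\qquad K(\mathcal M_1(L_1B)^\omega),\qquad K(L_0B).$$
The first satisfies $\mathrm{LQ}_3$ by Theorem A(2).

The ring $L_0B$ is coconnective with $\pi_0=\mathbb Q_p$ [BSSW]. A coconnective ring whose $\pi_0$ is a field has the same connective K-theory as that field [BuL, Theorem 1.1]. So $K(L_0B)$ satisfies $\mathrm{LQ}_1$.

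For the middle term, let $H$ be the kernel of the surjection $\mathbb G_2\to\mathbb Z_p$ defined by the reduced norm. Then $B\simeq(E^{hH})^{h\mathbb Z}$ [DH, §8]. The unit of $E^{hH}$ gives a ring map $S^{S^1}\to B$, which on the underlying spectrum $S\oplus\Sigma^{-1}S$ is $(1,\zeta)$. Chromatic splitting at height two and $p\ge5$, due to Hopkins using work of Shimomura–Yabe, says that this map is a $K(1)$-equivalence; see [Be]. Hence
$$L_{K(1)}B\simeq(L_{K(1)}S)^{S^1}$$
as rings.

Let $t$ denote the monodromy on $\mathrm{Fun}(S^1,\mathrm{Sp}_{K(1)})$, and put $x=t-1$. Let $\mathcal M$ be the subcategory of $x$-complete objects. The constant local system on $L_{K(1)}S/p$ is a compact generator of $\mathcal M$, with endomorphism ring $\mathrm{End}(L_{K(1)}S/p)^{S^1}$. The generator $L_{K(1)}B/p$ of $\mathcal M_1(L_1B)$ has the same endomorphism ring. The two categories are therefore equivalent.

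Let $E_1[[x]]\in\mathcal M$ be the completion of the free local system on $E_1$. We check the hypotheses of Theorem 5.1 for this object.

- If $\mathrm{map}(X,E_1[[x]])=0$, reduction modulo $x$ gives $E_1^*(X/x)=0$. Thus $X/x=0$, and $X=0$ by completeness.
- On the compact generator, $h$ has the value $\Sigma^{-1}\mathrm{map}(S/p,E_1)$, which has finite homotopy groups.
- The endomorphism ring is $K(1)$-local, with homotopy $(\pi_*\mathrm{End}(E_1))[[x]]$. Its $\pi_0$ is $\mathbb Z_p[[\mathbb Z_p^\times]][[x]]$. This is a finite product of power series rings over $\mathbb Z_p$, so it is compact regular.

The middle term therefore satisfies $\mathrm{LQ}_2$, and $K(B)$ satisfies $\mathrm{LQ}_3$. ∎

## References

- [ABG] B. Antieau, T. Barthel, D. Gepner, *On localization sequences in the algebraic K-theory of ring spectra*, J. Eur. Math. Soc. 20 (2018).
- [AK] G. Angelini-Knoll, *Syntomic cohomology of truncated Brown–Peterson spectra*, arXiv:2602.14380.
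- [AKAR] G. Angelini-Knoll, C. Ausoni, J. Rognes, *Algebraic K-theory of real topological K-theory*, arXiv:2309.11463.
- [AKHW] G. Angelini-Knoll, J. Hahn, D. Wilson, *Syntomic cohomology of Morava K-theory*, arXiv:2410.07048.
- [AnR] V. Angeltveit, J. Rognes, *Hopf algebra structure on topological Hochschild homology*, Algebr. Geom. Topol. 5 (2005).
- [AR02] C. Ausoni, J. Rognes, *Algebraic K-theory of topological K-theory*, Acta Math. 188 (2002).
- [AR08] C. Ausoni, J. Rognes, *The chromatic red-shift in algebraic K-theory*, Enseign. Math. 54 (2008).
- [Au] C. Ausoni, *On the algebraic K-theory of the complex K-theory spectrum*, Invent. Math. 180 (2010).
- [Ba] C. Barwick, *On exact ∞-categories and the theorem of the heart*, Compos. Math. 151 (2015).
- [BaL] C. Barwick, T. Lawson, *Regularity of structured ring spectra and localization in K-theory*, arXiv:1402.6038.
- [Be] M. Behrens, *The homotopy groups of the E(2)-local sphere at p > 3, revisited*, Adv. Math. 230 (2012).
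- [BHLS] R. Burklund, J. Hahn, I. Levy, T. Schlank, *K-theoretic counterexamples to Ravenel's telescope conjecture*, arXiv:2310.17459.
- [BM] A. Blumberg, M. Mandell, *The localization sequence for the algebraic K-theory of topological K-theory*, Acta Math. 200 (2008).
- [BSSW] T. Barthel, T. Schlank, N. Stapleton, J. Weinstein, *On the rationalization of the K(n)-local sphere*, arXiv:2402.00960.
- [BuL] R. Burklund, I. Levy, *On the K-theory of regular coconnective algebras*, Selecta Math. 29 (2023).
- [CM] D. Clausen, A. Mathew, *Hyperdescent and étale K-theory*, Invent. Math. 225 (2021).
- [CMM] D. Clausen, A. Mathew, M. Morrow, *K-theory and topological cyclic homology of henselian pairs*, J. Amer. Math. Soc. 34 (2021).
- [CMNN] D. Clausen, A. Mathew, N. Naumann, J. Noel, *Descent and vanishing in chromatic algebraic K-theory via group actions*, arXiv:2011.08233.
- [DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, *Analytic pro-p groups*, 2nd ed., Cambridge, 1999.
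- [DGM] B. Dundas, T. Goodwillie, R. McCarthy, *The local structure of algebraic K-theory*, Springer, 2013.
- [DH] E. Devinatz, M. Hopkins, *Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups*, Topology 43 (2004).
- [HA] J. Lurie, *Higher Algebra*, 2017.
- [Ho] M. Hovey, *Operations and co-operations in Morava E-theory*, Homology Homotopy Appl. 6 (2004).
- [HRW] J. Hahn, A. Raksit, D. Wilson, *A motivic filtration on the topological cyclic homology of commutative ring spectra*, arXiv:2206.11208.
- [HS] M. Hovey, N. Strickland, *Morava K-theories and localisation*, Mem. Amer. Math. Soc. 139 (1999).
- [HW] J. Hahn, D. Wilson, *Redshift and multiplication for truncated Brown–Peterson spectra*, Ann. of Math. 196 (2022).
- [KMN] A. Krause, J. McCandless, T. Nikolaus, *Polygonic spectra and TR with coefficients*, arXiv:2302.07686.
- [Le] I. Levy, *The algebraic K-theory of the K(1)-local sphere via TC*, arXiv:2209.05314.
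- [LS] I. Levy, V. Sosnilo, *c-structures and trace methods beyond connective rings*, arXiv:2509.14774.
- [LT] M. Land, G. Tamme, *On the K-theory of pullbacks*, Ann. of Math. 190 (2019).
- [Ma] A. Mathew, *On K(1)-local TR*, arXiv:2005.08744.
- [Mi] S. Mitchell, *Finite complexes with A(n)-free cohomology*, Topology 24 (1985).
- [MR] M. Mahowald, C. Rezk, *Brown–Comenetz duality and the Adams spectral sequence*, Amer. J. Math. 121 (1999).
- [NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
- [Ro] J. Rognes, *Galois extensions of structured ring spectra*, Mem. Amer. Math. Soc. 192 (2008).
- [Wa] F. Waldhausen, *Algebraic K-theory of spaces, localization, and the chromatic filtration of stable homotopy*, Lecture Notes in Math. 1051 (1984).
- [Yu] A. Yuan, *Examples of chromatic redshift in algebraic K-theory*, arXiv:2111.10837.
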